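# A Market Model for No-Signaling Proofs with a Growing Number of Provers

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how the power of one-round no-signaling proof systems grows with the number $k$ of provers. Up to polynomial changes in $k$, they accept exactly the languages that an alternating machine decides in polynomial space and time $n^k$. For $k=O(\log n/\log\log n)$, the match holds up to constant factors in $k$. In particular, any number of provers that tends to infinity suffices to verify superpolynomial-time computations with bounded error. Both directions treat a strategy as a system of prices for conjunctions of answers, and study an arbitrageur who trades in them.

## 1 GENERAL MOTIVATIONS

A group of provers is *no-signaling* if the answers of any subgroup reveal nothing about the questions put to the others. Proofs that remain sound against such provers underlie one-round schemes for delegating computation (Kalai, Raz, and Rothblum 2014). We describe two questions about these proofs, and then the economic model whose vocabulary we borrow.

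### 1.1 THE NUMBER OF PROVERS

How much does each additional prover contribute? Two provers give exactly PSPACE (Ito, Kobayashi, and Matsumoto 2009; Ito 2010). Polynomially many give exactly EXP: Kalai, Raz, and Rothblum (2014) verify deterministic time $T$ with $(\log T)^{O(1)}$ provers. Holden and Kalai (2020) pose the problem of characterizing the range in between.

For running times just above polynomial, the known protocol still needs polylogarithmically many provers. It does not tell us what can be done with, say, $\log\log n$ of them.

### 1.2 THE ROLE OF ERROR

The closest earlier result is that of Holden and Kalai (2020): systems with $O(\sqrt{\log n})$ provers and *negligible* error accept only PSPACE. One might expect the same to hold for bounded error. The usual tool for connecting the two cases is missing, since parallel repetition can fail for three no-signaling provers (Holmgren and Yang 2019). We show that with bounded error, far fewer provers already verify superpolynomial time.

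### 1.3 PROBABILITIES AS PRICES

Pennock and Wellman (1996) represent a Bayesian network by an economy. Its goods are conjunctions of events, and its prices are their probabilities. Consumers carry the conditional probabilities, and arbitrageurs enforce the rule that a conjunction costs as much as its refinements together. Constant elasticity of substitution (CES) preferences replace linear ones so that demand responds gradually to prices.

The no-signaling conditions are arbitrage identities of exactly this kind. The difference is that a Bayesian network fixes an order of the variables, while an arbitrageur facing $k$ provers may choose each question after seeing the earlier answers. We find that these $k$ adaptive choices govern the complexity. A market can be solved with one nested loop per choice, and the arbitrageur can use each choice to narrow a search by a factor of $n$.

## 2 OVERVIEW

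Let $\mathrm{MIP}^{ns}(k)$ be the class of languages with $k$-prover no-signaling proofs. Let $\mathrm A(d)$ be the class decided by alternating machines in polynomial space and time $n^{O(d)}$. We prove

$$\mathrm{MIP}^{ns}(k^{O(1)})=\mathrm A(k^{O(1)})\quad\text{for all } 2\le k\le \mathrm{poly}(n),$$

$$\mathrm{MIP}^{ns}(O(k))=\mathrm A(k)\quad\text{for } k=O(\log n/\log\log n).$$

The two ends of this scale are PSPACE and EXP. Our subject is the range between them.

Section 3 gives definitions, and Section 4 introduces the traders. Section 5 proves the characterization in three stages. Section 6 works through an example, and Section 7 discusses consequences and limitations.

## 3 FUNDAMENTALS

### 3.1 GAMES AND GOODS

A verifier sends each prover $i$ a question from a finite set $Q_i$ and receives an answer from a finite set $A_i$. A *good* $\alpha$ is a partial transcript: a set of $|\alpha|$ provers, with a question and an answer for each. It is *full* if $|\alpha|=k$. An *open question* of $\alpha$ is a question $v$ to a prover outside $\alpha$, and $\alpha vb$ is the good obtained by adding $v$ with answer $b$.

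A nonnegative price system $p$ is *coherent* if $p(\emptyset)=1$ and

$$p(\alpha)=\sum_b p(\alpha vb)\quad\text{for every } \alpha \text{ and every open question } v. \tag{1}$$

Coherent systems are the same as no-signaling strategies, with $p(\alpha)$ the probability of $\alpha$'s answers given its questions.

For a full good, let $c(\alpha)$ be the probability that the verifier asks its questions and would accept its answers. The *value* $\omega$ is the maximum of $c\cdot p$ over coherent $p$. Let $N\ge2$ bound $k!\prod_i|Q_i||A_i|$, and let $\log N$ bound the bit length of each $c(\alpha)$. For a polynomial-time verifier we may take $N=2^{\mathrm{poly}(n)}$.

### 3.2 COMPLEXITY CLASSES

The functions $k(n)\ge2$ and $d(n)\ge1$ are polynomially bounded and computable in time $\mathrm{poly}(n)$. Following Ito (2010), a language is in $\mathrm{MIP}^{ns}(k)$ if a polynomial-time verifier with $k$ provers has value at least $\omega_1(n)$ on members and at most $\omega_0(n)$ on nonmembers. The thresholds are efficiently computable and satisfy $\omega_1-\omega_0\ge1/\mathrm{poly}(n)$.

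By Chandra, Kozen, and Stockmeyer (1981), $\mathrm A(1)=\mathrm{PSPACE}$, $\mathrm A(\mathrm{poly})=\mathrm{EXP}$, and $\mathrm{DTIME}(n^d)\subseteq\mathrm A(d)$. An alternating machine evaluates a uniform circuit of size $2^{\mathrm{poly}(n)}$ and depth $t$ in polynomial space and time $t\cdot\mathrm{poly}(n)$, by storing one gate name at a time (Ruzzo 1981).

## 4 MARKET BUILDING BLOCKS

### 4.1 THE ARBITRAGEURS

An arbitrageur questions the provers in sequence, each question being a function of the earlier answers. We assign each answer string the price of the resulting transcript.

**Theorem 1** *For coherent $p$, these prices form a probability distribution. If the questions to a set $S$ of provers do not depend on any answer, then the answers of $S$ have the distribution that $p$ assigns to those questions.*

**Proof.** Sum over the answers of the provers outside $S$, from last to first. No remaining question depends on the answer being summed, so (1) deletes that prover from the transcript. The case $S=\emptyset$ gives the first claim. □

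Now let $x\ge0$ be arbitrary prices on the full goods. An arbitrageur can assemble any other good by refining it adaptively. The dearest and cheapest ways to do so define an *ask* $U$ and a *bid* $L$. Both equal $x$ on full goods, and otherwise

$$U(\alpha)=\max_v\sum_bU(\alpha vb),\qquad L(\alpha)=\min_v\sum_bL(\alpha vb).$$

Let $K=\{x\ge0:U(\emptyset)\le1\}$, a compact convex set. For $x\in K$, the prices of all answers to a fixed tuple of questions sum to at most 1. Hence $x\le1$ and $c\cdot x\le1$. Also, $U(\emptyset)$ never exceeds the sum of all entries of $x$.

Prices with a small spread are nearly coherent.[1] Put $C=(4k)^k$.

**Theorem 2** *Every $x\in K$ satisfies $c\cdot x\le\omega+C(1-L(\emptyset))$.*

**Proof.** Let $V=U-L\ge0$ and $\kappa=4k$. Put $y(\alpha)=U(\alpha)+\kappa^{k-|\alpha|}V(\alpha)$ for $\alpha\ne\emptyset$, and $y(\emptyset)=Z=1+C(1-L(\emptyset))$. Since $U(\emptyset)\le1$, the number $Z$ is at least what the general formula would give.

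For a set $O$ of open questions of $\alpha$, addressed to distinct provers, define

$$y(\alpha;O)=\sum_{O'\subseteq O}(-1)^{|O'|}\sum_b y(\alpha O'b),$$

where $b$ ranges over answers to $O'$. For any further open question $v$,

$$y(\alpha;O)=\sum_b y(\alpha vb;O)+y(\alpha;O\cup\{v\}).$$

Thus $y/Z$ satisfies (1) in the game with an extra answer $\bot$, where $(\alpha;O)$ is the transcript in which the questions $O$ receive $\bot$.

We check nonnegativity for $t=|O|\ge1$. Let $j=k-|\alpha|\ge t$. The recursions give

$$L(\alpha)\le\sum_bU(\alpha O'b)\le U(\alpha),\qquad \sum_bV(\alpha O'b)\le V(\alpha).$$

The $U$ terms of $y(\alpha;O)$ therefore total at least $-2^{t-1}V(\alpha)$. The $V$ terms total at least

$$\kappa^jV(\alpha)\Big(1-\sum_{i\ge1}\tbinom ti\kappa^{-i}\Big)\ge\tfrac12\kappa^jV(\alpha),$$

because $(1+1/\kappa)^t\le e^{1/4}<3/2$. The sum of the two bounds is nonnegative.

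Let each prover replace $\bot$ by a fixed answer. The result is coherent and at least $x/Z$ on full goods. Hence $\omega\ge c\cdot x/Z\ge c\cdot x-(Z-1)$. □

---
[1] Holden and Kalai (2020) also convert relaxed strategies into exact ones, starting from the sub-no-signaling strategies of Lancien and Winter (2016). Their conversion loses a multiplicative factor, whereas we need an additive guarantee.

### 4.2 THE CONSUMERS

Consider a set $J$ of at most $2N$ consumers. Consumer $j$ values the full good $\alpha_j$ at $u_j\ge0$ per unit, up to a cap $\sigma_j\in(0,1]$. Every full good has at least one consumer. Total utility is

$$f(x)=\sum_ju_j\min\{\sigma_j,x(\alpha_j)\}.$$

We maximize $f$ over $K$ by an incremental process in the style of Luby and Nisan (1993) and Young (2001). CES aggregation keeps its marginal costs stable.

**Theorem 3** *Suppose $f\le B$ on $K$, and let $1/\gamma\ge10$ be an integer. A uniform circuit finds $x\in K$ and numbers $s_j\in[0,u_j]$ such that*

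$$\sum_j\big[s_j\sigma_j+(u_j-s_j)x'(\alpha_j)\big]\le f(x)+16\gamma B\quad\text{for all }x'\in K. \tag{2}$$

*Its depth is polynomial in $k$, $\log N$, $1/\gamma$, and the bit length of one input number. Its size is polynomial in these and $N$.*

**Proof.** For $y,z\in\mathbb R_+^J$, let $x^y(\alpha)=\max\{y_j:\alpha_j=\alpha\}$. Let $M_0(y,z)$ be the maximum of the numbers $z_j/\sigma_j$ and of $U(\emptyset)$ computed from $x^y$. Each path through this expression crosses at most $k+2$ maxima, each with at most $3N$ arguments.

Obtain $M$ by replacing each maximum with the CES form $(\sum a_i^P)^{1/P}$, where $P=\lceil(k+2)\ln(3N)/\gamma\rceil$. Then $M$ is convex, nondecreasing, and homogeneous of degree one, and $M_0\le M\le e^\gamma M_0$.

A partial derivative of $M$ is a nonnegative combination of products of at most $k+2$ factors of the form $(\text{input}/\text{output})^{P-1}$. Let $\delta=\gamma/((k+2)P)$. If every argument grows by a factor between $1$ and $1+\delta$, then every partial derivative grows by a factor of at most $e^\gamma$.

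Fix a target $\lambda>0$ and start from $y_j=\gamma\sigma_j/|J|$, so that $M(y,y)\le2\gamma$. Each round has three steps.

1. Stop if $M_0(y,y)\ge1$.
2. Compute $(g,g')$ between $e^{-\gamma}\nabla M(y,y)$ and $\nabla M(y,y)$, where $g$ and $g'$ correspond to the two arguments of $M$.
3. Multiply $y_j$ by $1+\delta$ for every $j$ with $\lambda(g_j+g'_j)<u_j$.

Allow $\lceil T_0/\gamma\rceil$ rounds, where $T_0=1+\ln(|J|/\gamma)/\ln(1+\delta)$.

*Suppose the process stops.* By convexity and the stability of the derivatives, each round raises $M(y,y)$ by at most $e^{2\gamma}/\lambda$ times the increase in $u\cdot y$. Let $\mu=M_0(y,y)\ge1$ at the end, and let $x=x^y/\mu$. Then $x\in K$ and

$$f(x)\ge u\cdot y/\mu\ge\lambda e^{-2\gamma}(\mu-2\gamma)/\mu\ge(1-4\gamma)\lambda.$$

*Suppose it does not stop.* A coordinate is multiplied only while $y_j<\sigma_j$, hence at most $T_0$ times. So the averages over all rounds satisfy $\lambda(\bar g_j+\bar g'_j)\ge(1-\gamma)u_j$. Set $s_j=\min\{u_j,\lambda\bar g'_j/(1-\gamma)\}$, which gives $u_j-s_j\le\lambda\bar g_j/(1-\gamma)$.

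For $x'\in K$, put $y'_j=x'(\alpha_j)$. Any gradient of $M$, applied to $(y',\sigma)$, is at most $M(y',\sigma)\le e^\gamma$, by convexity and homogeneity. The left side of (2) is thus at most $\lambda e^\gamma/(1-\gamma)\le(1+3\gamma)\lambda$.

Run the targets $\gamma B,2\gamma B,\dots,2B$ in parallel. The last cannot stop, since $f\le B$. Take $x$ from the largest target $\lambda$ that stops, or $x=0$ and $\lambda=0$ if none does. Take $s$ from the target $\lambda+\gamma B$. The two bounds differ by at most $16\gamma B$.

Finally, $M$ and its gradient are computed by $O(k)$ layers of sums, products, quotients, powers, and roots of positive numbers. No cancellation occurs, so polynomially many bits give the relative accuracy needed in step 2. □

## 5 THE MARKET SYSTEM

We establish three properties.

**Property 1 (Simulation)** *Every language in $\mathrm{MIP}^{ns}(k)$ is decided by an alternating machine in polynomial space and time $n^{O(k)}k^{O(k^2)}$.*

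**Property 2 (Verification)** *Every language in $\mathrm A(d)$ has a system with $O(d^4)$ provers. On members, ordinary deterministic provers are always accepted. On nonmembers, the value is at most $1/2$.*

**Property 3 (Linear cost)** *If $d=O(\log n)$, then $\mathrm A(d)\subseteq\mathrm{MIP}^{ns}(O(d))$.*

Stage one proves Property 1. Stage two turns a computation into a search problem for the arbitrageur. Stage three hides that search from the provers in two ways, which give Properties 2 and 3.

### 5.1 STAGE ONE: PRICING A GAME

Form a tree with $2k$ moves, in which an arbitrageur picks an open question, a *forecaster* picks an answer, and so on alternately. Each leaf $\ell$ determines a full good $\alpha_\ell$.

A *table* for a given depth assigns each node at that depth a probability distribution on its moves. The forecaster's tables play the role of the conditional probabilities of a Bayesian network. Let $\sigma(I)$ and $w(I)$ be the products of the forecaster's and the arbitrageur's probabilities on the path to node $I$. At each depth, $\sum_I\sigma(I)w(I)=1$. With any initial tables held fixed, the possible vectors $\sigma$ form a convex set, and so do the possible $w$ (von Stengel 1996).

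The forecaster chooses $X=(\sigma,x)$ with $x\in K$. The arbitrageur chooses $Y=(w,s)$ with $0\le s_\ell\le w(\ell)$. The forecaster receives

$$H(X,Y)=c\cdot x+C\sum_\ell\big[s_\ell\,\sigma(\ell)+(w(\ell)-s_\ell)\,x(\alpha_\ell)\big]. \tag{3}$$

This payoff is affine in each player's choice. We solve the game by nested multiplicative weights.[2]

**Theorem 4** *Property 1 (Simulation) holds.*

**Proof.** First, $\max_X\min_YH=\omega+C$. The forecaster guarantees this amount by taking both $\sigma$ and $x$ from an optimal coherent system. Against any $X$, the arbitrageur can take $s=0$ and follow the minima defining $L$. This gives $H=c\cdot x+CL(\emptyset)$, which is at most $\omega+C$ by Theorem 2.

Let $\mathcal T$ be a list of strictly positive tables for the first $i$ depths. The *gap* of a pair $(X,Y)$ consistent with $\mathcal T$ is $\max_{X'}H(X',Y)-\min_{Y'}H(X,Y')$, where $X'$ and $Y'$ are also consistent with $\mathcal T$. Fix an integer $1/\eta\ge2$. By downward induction on $i$, we compute a pair with gap at most

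$$G_i=16\gamma(C+1)+3\eta C(2k-i).$$

- **Base case.** For $i=2k$, both $\sigma$ and $w$ are fixed. Apply Theorem 3 with $B=C+1$. Each leaf supplies a consumer with value $Cw(\ell)$ and cap $\sigma(\ell)$. Each full good supplies one with value $c(\alpha)$ and cap 1. Then $f(x)=\min_YH(X,Y)$. Divide the leaf consumers' numbers $s_j$ by $C$ to obtain $Y$. Since $x'\le1$ on $K$, the left side of (2) is at least $H((\sigma,x'),Y)$. So the gap is at most $G_{2k}$.

- **Induction.** Suppose the next move is the forecaster's. Start with the uniform table $\tau_1$. For $t=1,\dots,T=\lceil\eta^{-2}\ln N\rceil$, recursively compute $(X_t,Y_t)$ for the list $(\mathcal T,\tau_t)$.

  Let $R(\ell)=s_\ell$, taken from $Y_t$. Extend $R$ upward by sums at the arbitrageur's nodes and maxima at the forecaster's. For nodes $I$ at the current depth, $g_t(I,b)=R(Ib)/w(I)$ lies in $[0,1]$. For any table $\tau$, the best payoff against $Y_t$ consistent with $(\mathcal T,\tau)$ is

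  $$\varphi_t(\tau)=\mathrm{const}_t+C\sum_I\sigma(I)w(I)\sum_b\tau(b|I)g_t(I,b).$$

  The weights $\sigma(I)w(I)$ are fixed by $\mathcal T$ and sum to one.

  Round $g_t$ down to a multiple $\hat g_t$ of $\eta$, and set $\tau_{t+1}(b|I)\propto\tau_t(b|I)(1+\eta\hat g_t(I,b))$. At each node, the total expected gain of this rule is at least $1-\eta$ times that of any fixed move, less $(\ln N)/\eta$ (Arora, Hazan, and Kale 2012). Including rounding, for every $\tau$,

  $$\tfrac1T\sum_t\varphi_t(\tau)\le\tfrac1T\sum_t\varphi_t(\tau_t)+3\eta C.$$

  Return the averages $(\bar X,\bar Y)$. Any $X'$ consistent with $\mathcal T$ uses some table $\tau$ next. Any $Y'$ consistent with $\mathcal T$ is consistent with every $(\mathcal T,\tau_t)$, so $\varphi_t(\tau_t)\le H(X_t,Y')+G_{i+1}$. Therefore

  $$H(X',\bar Y)\le H(\bar X,Y')+G_{i+1}+3\eta C.$$

  If the next move is the arbitrageur's, take $R(\ell)=\min\{\sigma(\ell),x(\alpha_\ell)\}$ from $X_t$. Use sums at the forecaster's nodes and minima at the arbitrageur's. Then $g_t(I,v)=R(Iv)/\sigma(I)\in[0,1]$, and the same argument applies with gains $1-g_t$.

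Choose $1/\gamma$ and $1/\eta$ of order $kC\cdot\mathrm{poly}(n)$, so that $G_0<(\omega_1-\omega_0)/2$. The payoff of the final pair is within $G_0$ of $\omega+C$, which decides membership.

We have $T=k^{O(k)}\mathrm{poly}(n)$, and there are $T^{2k}$ sequential calls to Theorem 3. The table entries are exact rationals with $O(T\log(1/\eta)+\log N)$ bits. The returned averages have at most $2^{\mathrm{poly}(n)}$ bits, so arithmetic on them has polynomial depth. The whole circuit has size $2^{\mathrm{poly}(n)}$ and depth $n^{O(k)}k^{O(k^2)}$. Its gates are named by lists of loop counters, so it is uniform. Its input bits, the entries of $c$, are computable in polynomial space, and hence in alternating polynomial time. Section 3.2 completes the proof. □

---
[2] Gutoski and Wu (2013) combine a penalty, a rounding theorem, and two levels of multiplicative weights for games in which one player finishes before the other begins.

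### 5.2 STAGE TWO: THE COMPUTATION

Fix a language in $\mathrm A(d)$ and an input of length $n\ge2$. We encode the computation as a sequence of low-degree polynomials and let the arbitrageur search for the first false one. The plan follows the refereed games of Feige and Kilian (1997), with the degree reduction of Shen (1992). Here there is no competing prover to conduct the search, so the verifier's tests must cover it implicitly.

**States.** Encode configurations by strings in $\{0,1\}^m$, with $m=\mathrm{poly}(n)$. The first bit marks acceptance and the second marks a universal state. Each configuration has two successors, and a halting configuration is its own successor. Over a field $\mathbb F$, the successor maps extend to efficiently computable polynomial maps $S_0,S_1$ of degree $\mathrm{poly}(n)$. Let $b^*$ be the initial configuration.

Define vectors of polynomials $F_t=(F_t^0,\dots,F_t^m,F_t^{\rm out})$ on $\mathbb F^m$. Every component of $F_0(r)$ is $r_1$. With $a_i=F_t^m(S_ir)$, set

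$$\begin{aligned}
F_{t+1}^0(r)&=r_2a_0a_1+(1-r_2)(a_0+a_1-a_0a_1),\\
F_{t+1}^i(r)&=(1-r_i)F_t^{i-1}(r|_{r_i=0})+r_iF_t^{i-1}(r|_{r_i=1})\qquad(1\le i\le m),\\
F_{t+1}^{\rm out}(r)&=F_t^m(b^*).
\end{aligned}$$

By induction, $F_t^i$ has degree at most one in each of $r_1,\dots,r_i$. So $F_t^m$ is multilinear, and all total degrees are $\mathrm{poly}(n)$, uniformly in $t$. On Boolean points, $F_t^m$ indicates acceptance within $\lfloor t/(m+1)\rfloor$ steps. Hence for some $D=O(d)$, the polynomial $F^{\rm out}_{n^D}$ is the constant 1 on members and 0 on nonmembers.

The recurrence has the form

$$F_{t+1}(r)=\Phi\big(r,F_t(\gamma_1r),\dots,F_t(\gamma_hr)\big),$$

with $h=2m+3$ efficiently computable maps $\gamma_i$. In the values of $F_t$, the map $\Phi$ is a linear part plus a quadratic part.

Let $\beta=\mathrm{poly}(n)$ be at least $h$ and bound the degree of every $F_t$ along curves of degree $h$. Take $\mathbb F$ to be an explicit binary field of size $2^{\mathrm{poly}(n)}$, at least $8\beta n^D$. Small integers denote distinct field elements, with 0 denoting zero.

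**Probes.** Draw independent uniform points $\rho_0,\rho_1\in\mathbb F^m$. Draw $\theta_0,\theta_1$ independently and uniformly from a fixed half of $\mathbb F$ that avoids $1,\dots,h$. For $a\in\{0,1\}$, let $\Gamma_a$ be the curve of degree at most $h$ with

$$\Gamma_a(i)=\gamma_i\rho_a\quad(1\le i\le h),\qquad\Gamma_a(\theta_a)=\rho_{1-a}.$$

Call $o_a=(\rho_a,\Gamma_a)$ a *probe*. Given $\rho_a$ and $\theta_a$, the curve is uniform among those through the $h$ prescribed points. Thus $o_a$ is independent of $\theta_a$.

**Records.** A string $\iota$ of $j$ base-$n$ digits names a time interval of length $n^{D-j}$. For each $a$ we define records that depend only on $o_a$ and $\iota$.

- For $j<D$, the record $W_j^a(\iota)$ lists $F_t(\rho_a)$ at the $n+1$ equally spaced times of the interval, endpoints included. Its entries are indexed $0,\dots,n$.
- For $j=D$, the interval is $[t,t+1]$, and $W_D^a(\iota)=(F_t(\rho_a),F_{t+1}(\rho_a))$.
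- For $j=D$, the record $E^a(\iota)$ is the coefficient list of $F_t\circ\Gamma_a$, a vector of polynomials of degree at most $\beta$.

Represent digit $i$ by the unit vector $e_i\in\mathbb F^n$, and extend the records multilinearly to $z=(z_1,\dots,z_D)\in(\mathbb F^n)^D$. The record $W_j^a$ depends only on $z_1,\dots,z_j$. On members of the language, for all $z$ and $1\le j\le D$,

$$\mathrm{first}(W_0^a)=F_0(\rho_a),\qquad \mathrm{last}(W_0^a)^{\rm out}=1, \tag{4}$$

$$\mathrm{first}(W_j^a)=\sum_iz_{j,i}W_{j-1}^a[i],\qquad\mathrm{last}(W_j^a)=\sum_iz_{j,i}W_{j-1}^a[i+1], \tag{5}$$

$$E^a(z)\text{ evaluated at }\theta_a=\mathrm{first}(W_D^{1-a}(z)). \tag{6}$$

Write $\Phi(\rho_a,E(1),\dots,E(h))=\Lambda^aE+\Psi^a(E,E)$, with $\Lambda^a$ linear and $\Psi^a$ bilinear. Put $\chi(z')=\prod_j\sum_iz'_{j,i}$. There are multilinear records $G^a_{j,i,i'}$, not depending on $z_j$ or $z'_j$, such that

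$$\begin{aligned}&\big(\mathrm{last}(W_D^a(z))-\Lambda^aE^a(z)\big)\chi(z')-\Psi^a(E^a(z),E^a(z'))\\&\qquad=\sum_j\sum_{i\ne i'}z_{j,i}\,z'_{j,i'}\,G^a_{j,i,i'}(z,z').\end{aligned} \tag{7}$$

To see this, note that the left side is multilinear, with one monomial for each pair $(\iota,\iota')$ of digit strings. The recurrence makes the coefficient zero when $\iota=\iota'$. Group the other monomials by the first position at which the two strings differ.

When $z=z'$ represents a digit string, (7) reduces to

$$\mathrm{last}(W_D^a)=\Phi(\rho_a,E^a(1),\dots,E^a(h)). \tag{8}$$

**Readings.** A *reading procedure* for a digit string questions the provers in steps $0,\dots,D$. The questions at step $j$ depend on the probes, on private coins, and on the first $j$ digits. After step $j$, the answers determine claimed values, or *readings*, of $W_j^0$ and $W_j^1$. After step $D$ they also determine readings of $E^0$ and $E^1$.

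We require one more condition. For fixed digits, the reading of $E^a$ uses only provers whose questions are determined by $o_a$ and the private coins.

**Theorem 5** *Fix a nonmember, a coherent strategy, and a reading procedure. The arbitrageur can choose the digits adaptively so that, with probability at least $1/2$, the readings violate one of (4), (5), (6), (8).*

**Proof.** Call a position in a list *right* if its readings for both $a=0$ and $a=1$ are the true values. After step $j-1$, choose as digit $j$ the least $i$ such that position $i$ is right and position $i+1$ is not. If there is none, choose 0.

Suppose the four equations hold. By (4), the first list begins with a right position and ends with a wrong one. By (5), every later list does too. So in the final interval $[t,t+1]$, time $t$ is right and time $t+1$ is wrong for some $a$. By (8), the reading of $E^a$ differs from $F_t\circ\Gamma_a$. By (6), the two agree at $\theta_a$. Call this event a *collision*.

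Fix $a$ and a digit string $\iota$. The probability that the arbitrageur chooses $\iota$ and a collision occurs is at most the probability of a collision when $\iota$ is fixed in advance. This is because the transcripts in question have the same prices in both experiments.

With $\iota$ fixed, the pair consisting of $o_a$ and the reading of $E^a$ is independent of $\theta_a$, by Theorem 1. So a collision has probability at most $2\beta/|\mathbb F|$. Summing over $a$ and $\iota$ gives $4\beta n^D/|\mathbb F|\le1/2$. □

### 5.3 STAGE THREE: HIDING THE SEARCH

A verifier that guessed the arbitrageur's digits would succeed with probability only $n^{-D}$. Instead we divide its checks into groups such that the questions of any one group reveal nothing about the digits. This is instance hiding in the sense of Beaver and Feigenbaum (1990). Our first construction uses a grid of the kind found in low-degree testing (Rubinfeld and Sudan 1996).

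**Theorem 6** *Property 2 (Verification) holds.*

**Proof.** Let $\Delta=2D$ and $\nu=2\Delta+1$. There is a prover $(a,j,\xi,\zeta)$ for each $a\in\{0,1\}$, $0\le j\le D$, $1\le\xi\le\nu$, and $0\le\zeta\le\nu$. The verifier draws the probes and uniform $u,v,w\in(\mathbb F^n)^D$. With $z=0$, it forms the points

$$P(\xi,\zeta)=z+\xi u+\zeta v+\xi\zeta w.$$

Prover $(a,j,\xi,\zeta)$ receives $o_a$ and the first $j$ blocks of $P(\xi,\zeta)$. It reports $W_j^a$ at that point. If $j=D$, it also reports $E^a(P)$ and all the $G^a(P,P)$. The verifier makes $2\nu$ groups of checks.

- **Row $\xi$.** Every reported quantity is a polynomial of degree at most $\Delta$ in $\zeta$. The reports at $\zeta=0$ satisfy (4)–(7) at the point $P(\xi,0)$, with both arguments of (7) equal to that point.
- **Column $\zeta\ne0$.** Every reported quantity is a polynomial of degree at most $\Delta$ in $\xi$.

Rows and columns lie on lines, and all records have total degree at most $\Delta$. So truthful provers always pass on members.

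Fix a nonmember and a coherent strategy that is rejected with probability $\varepsilon$. The arbitrageur uses the same questions, except that $z_j$ is the unit vector of its $j$th digit. At step $j$ it questions the provers with index $j$. A reading is obtained by interpolating the reports at $(1,0),\dots,(\Delta+1,0)$ and evaluating at $\xi=0$. This is a reading procedure.

Suppose all checks pass. By the row checks, a report at $(\xi,0)$ is a fixed linear combination of those at $(\xi,1),\dots,(\xi,\Delta+1)$. By the column checks, it is therefore a polynomial of degree at most $\Delta$ in $\xi$. Each of (4)–(7) then becomes an equation of degree at most $2\Delta$ in $\xi$ that holds at $\nu$ points. It holds at $\xi=0$ as well, where $P=z$. So the readings satisfy (4), (5), (6), and (8). By Theorem 5, some group fails with probability at least $1/(4\nu)$.

The questions in row $\xi$ are determined by the probes and by the vectors $z+\xi u$ and $v+\xi w$. We may draw these two vectors and $w$ uniformly in advance, and solve for $u_j$ and $v_j$ once $z_j$ is chosen. This does not change the experiment. The row's questions now depend on no answer, and jointly with the probes and the $\theta_a$ they have the verifier's distribution. By Theorem 1, the row fails with probability at most $\varepsilon$. The same argument applies to a column, using $z+\zeta v$ and $u+\zeta w$. Hence $\varepsilon\ge1/(4\nu)$.

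This system has $O(D^3)$ provers. Run it on $4\nu$ disjoint teams with independent coins. Conditioned on the transcripts of the other teams, each team remains coherent. So all are accepted with probability at most $(1-1/(4\nu))^{4\nu}<1/2$. □

The second construction needs only three provers per digit and no degree test. Its honest provers use no-signaling correlations of the type studied by Barrett and Pironio (2005).

**Theorem 7** *Property 3 (Linear cost) holds. Specifically, $3D+2$ provers give value 1 on members and at most $1-9^{-D}/2$ on nonmembers.*

**Proof.** Two provers receive $o_0$ and $o_1$, respectively. For each $1\le j\le D$, three provers receive independent uniform vectors $z_j^1,z_j^2,z_j^3\in\mathbb F^n$. A *pattern* $s\in\{1,2,3\}^D$ selects the point $z^s=(z_j^{s_j})_j$.

Consider the entries $W_j^a(z^s)$, $E^a(z^s)$, and $G^a_{j,i,i'}(z^s,z^{s'})$. Each entry is indexed only by those pattern coordinates on which it depends. Its *holders* are the prover who receives $o_a$ and the provers whose vectors occur in it. Every holder reports one share of the entry, and the claimed value is the sum of the shares. Since $D=O(\log n)$, the answers have polynomial length.

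For each of the $9^D$ pairs $(s,s')$, the verifier checks (4)–(6) at $z^s$ and (7) at $(z^s,z^{s'})$.

Honest provers report uniformly random shares with the correct sum, independently for different entries. This is no-signaling. A set of provers that includes all holders of an entry has all the questions that determine it, and any other set sees uniform shares. On members, these provers always pass.

Fix a nonmember and a coherent strategy rejected with probability $\varepsilon$. At step 0, the arbitrageur sends the probes. At step $j$, it sends three vectors that are uniform subject to $z_j^1+z_j^2+z_j^3=e_{\iota_j}$, where $\iota_j$ is its $j$th digit. The reading of $W_j^a$ or $E^a$ is the sum of the corresponding claimed entries over all their indices. This is a reading procedure.

Suppose all checks pass. Equation (4) holds directly. Summing (5) and (6) over patterns gives the same equations for the readings. Now sum (7) over $(s,s')$. Since $\sum_{s'}\chi(z^{s'})=1$, the left side becomes the difference between the two sides of (8). On the right, the claimed $G^a_{j,i,i'}$ does not depend on $s_j$ or $s'_j$. Summing over these two coordinates produces the factor $(e_{\iota_j})_i(e_{\iota_j})_{i'}$, which is zero for $i\ne i'$. So (8) holds.

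The checks for one pair $(s,s')$ involve at most two of the three provers for each digit. Their vectors are uniform and may be drawn in advance. By Theorem 1, these checks fail with probability at most $\varepsilon$. Theorem 5 gives $9^D\varepsilon\ge1/2$. □

**Theorem 8** *For every $k$, $\mathrm{MIP}^{ns}(k^{O(1)})=\mathrm A(k^{O(1)})$. If $k=O(\log n/\log\log n)$, then $\mathrm{MIP}^{ns}(O(k))=\mathrm A(k)$.*

**Proof.** Since $k\le\mathrm{poly}(n)$, Property 1 gives $\mathrm{MIP}^{ns}(k)\subseteq\mathrm A(k^2)$. Together with Property 2, this proves the first equality. In the second range, $k\log k=O(\log n)$, so the time bound in Property 1 is $n^{O(k)}$. Property 3 gives the reverse inclusion. □

## 6 AN EXAMPLE MARKET

Take $n=10$ and $D=2$, so that the computation has states $F_0,\dots,F_{100}$ and Theorem 7 uses eight provers. Suppose the provers' claims are true through time 47 and false afterward. A verifier that inspected one random transition would find the error with probability $1/100$.

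The arbitrageur first reads the states at times $0,10,\dots,100$. It finds that 40 is right and 50 is wrong, so it splits $e_4$ among the first three digit provers. It then reads times $40,41,\dots,50$ and splits $e_7$ among the other three. Its readings now contain a false transition from 47 to 48.

Barring a collision, one of the 81 groups of checks must fail. No group sees all three shares of either digit, so each group behaves just as it does under the verifier's own questions. The verifier therefore rejects with probability at least $1/162$.

This bound does not depend on $n$. With $n=10^6$, the same eight provers and the same bound cover $10^{12}$ transitions. Every three further provers multiply the number of transitions by $n$ and divide the bound by nine.

## 7 DISCUSSION

We have identified the number of no-signaling provers with the exponent of alternating time, under a polynomial space bound. For example, $O(\log\log n)$ provers correspond exactly to time $n^{O(\log\log n)}$. Polylogarithmically many correspond exactly to quasipolynomial time.

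Two consequences concern error. First, if $k(n)\to\infty$, then Property 2 gives $k$-prover systems with soundness $1/2$ for $\mathrm{DTIME}(n^d)$, for some $d(n)\to\infty$. So the PSPACE bound of Holden and Kalai (2020) cannot extend to bounded error for any growing number of provers, unless PSPACE contains a superpolynomial time class.

Second, any $k$-prover system with an inverse-polynomial gap can be replaced by one with $O(k^8)$ provers, perfect completeness, ordinary honest provers, and soundness $1/2$. Repetition with fresh teams would in general multiply the number of provers by a polynomial in $n$.

The results have limits. Above $\log n/\log\log n$ provers, we determine the exponent only up to a polynomial. The protocol with linearly many provers needs honest provers who are themselves no-signaling, and its gap shrinks exponentially in their number. We also have not treated quantum messages, a case raised by Ito (2010), where the consumers' demands would be matrices and the argument of Theorem 3 does not apply.
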